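\documentclass[oneside,english]{amsart}
\usepackage[T1]{fontenc}
\usepackage{geometry}
\usepackage{amsthm,amssymb}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\x}{\mathbf{x}}
\newcommand{\y}{\mathbf{y}}
\newcommand{\z}{\mathbf{z}}
\newcommand{\m}{\mathbf{m}}
\newcommand{\n}{\mathbf{n}}
\newcommand{\p}{\mathbf{p}}
\newcommand{\zero}{\mathbf{0}}
\newcommand{\dist}{\mathbf{d}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}

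\begin{document}

\title[Hyperbolic equations driven by rough fields]{An extension lemma for rough fields on hyper-cubes and hyperbolic equations driven by fractional sheets with Hurst indices above $1/4$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a path-wise solution theory for $\partial_1\cdots\partial_kY=f(Y)\,\partial_1\cdots\partial_kX$ below the Young regime, for every $k\geq1$. It yields local existence, uniqueness, stability and Wong--Zakai convergence for every fractional Brownian sheet whose Hurst indices all exceed $\frac14$, and this range is optimal. The one-dimensional wave equation with multiplicative space-time white noise is included. We also show that, in the Young regime $\alpha\in(\frac12,1)^k$, all equations with smooth bounded $f$ have global solutions if and only if $\alpha_1+\dots+\alpha_k\geq k-1$.
\end{abstract}

\maketitle
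\tableofcontents

\section{Introduction}

Path-wise methods divide the study of a stochastic equation into two steps. Probability is used to estimate finitely many polynomial expressions in the noise, and the equation is then solved deterministically. For $dY_t=f(Y_t)dX_t$ this is the theory of rough paths of T. Lyons \cite{Lyons}. L. Coutin and Z. Qian \cite{CQ} showed that it applies canonically to fractional Brownian motion precisely when the Hurst index exceeds $\frac14$.

In this article we reach the same range for fields. We study
\begin{equation}\label{eq:main}
Y(\x)=\xi(\x)+\int_{\zero}^{\x}f(Y(\z))\,X(d\z),\qquad \x\in[0,1]^k,
\end{equation}
where $X(d\z)=\dot X(\z)d\z$ with $\dot X=\partial_1\cdots\partial_kX$, and $\xi$ carries the boundary values. For $k=2$ this is the wave equation in null coordinates, which for the Brownian sheet is classically treated with the stochastic integral in the plane \cite{CW}.

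Suppose first that $X$ has H\"older exponents $\alpha_i>\frac12$. Young integration in the plane is due to Towghi \cite{Tow} and to Quer-Sardanyons and Tindel \cite{QT}, and the latter authors used it to solve the wave equation. Harang \cite{Har}, whose article is our starting point, studied \eqref{eq:main} in this regime for general $k$. Non-linear Young equations in the plane are treated in \cite{BHR}.

Less is known below the Young regime. Chouk and Gubinelli \cite{CG} constructed $\int f(X)dX$ for $k=2$ and exponents above $\frac13$, and left the equation open; see also Hakiki and Tindel \cite{HT} on the change of variables formula. Cass, Crisan, Iannucci and Turner \cite{CCIT} solve two-parameter equations in which the driver is a product of two rough paths. Chapouto, Li and Oh \cite{CLO} prove path-wise local well-posedness for non-linear wave equations with linear multiplicative noise that is white in time. In one space dimension they allow noise that is almost white in space, which they identify as the limit of one-parameter rough paths. We know of no earlier path-wise theory for \eqref{eq:main} that covers the Brownian sheet.

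Our main result (Theorems \ref{thm:det} and \ref{thm:fbs}) concerns a fractional Brownian sheet $X$ with
\[
H_1,\dots,H_k>\tfrac14 .
\]
Outside one null set, for all smooth $f$ and all $\xi$ with H\"older exponents above $\max(\frac12,1-H_i)$, equation \eqref{eq:main} has a solution on a slab $[0,T]\times[0,1]^{k-1}$. It is unique in a ball of controlled fields, it is a Lipschitz function of $\xi$ and of finitely many multilinear operators built from $X$, and it is the limit of the classical solutions for mollified noise. The last property fails as soon as one $H_i\leq\frac14$ (Proposition \ref{prop:sharp}). The Cauchy problem for the wave equation with space-time white noise is covered by Corollary \ref{cor:wave}.

The difficulty is that an expansion of $Y$ in one direction has coefficients which are rough integrals in the other directions, so the usual expansions do not terminate. We therefore keep the whole Picard series, and localize each integration in a tree $\tau$ at a frequency $2^{n_v}$. The main step is an extension lemma, which says that a bound
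\[
\|X_\tau\|\leq M^{|\tau|}\prod_{v\in\tau}2^{-cn_v}
\]
for finitely many trees implies the same bound, with $c/2$ in place of $c$, for all trees. To prove it we cut a large tree into small ones, at places chosen according to the frequencies. Probability is only needed to find a $c>0$ that does not depend on the size of the tree.

The lemma plays the role of Lyons' extension theorem, and its averaging over depths resembles the shifting argument of Baker \cite{Baker} in graph algorithms. Controlled objects and tree expansions go back to Gubinelli \cite{Gub04,Gub10}, and the use of frequency blocks in this context to \cite{GIP}. We also use a higher order form of Meyer's telescoping series \cite{Meyer}, and power counting in the manner of Weinberg \cite{Wei} and Hairer and Quastel \cite{HQ}.

A deterministic theory for \eqref{eq:main} has to be local, even for Young fields. Theorem 17 of \cite{Har} (in the version of June 2018) asserts global existence for all $\alpha\in(\frac12,1)^k$. We show in Theorem \ref{thm:young} that, for smooth bounded $f$, this is true if and only if
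\[
\alpha_1+\dots+\alpha_k\geq k-1,
\]
so that the assertion needs a correction when $k\geq3$. For fractional sheets with all $H_i>\frac14$ we obtain global solutions if $\sum_iH_i>k-1$, or if $f$ is affine (Theorem \ref{thm:global}). We do not settle global path-wise existence for non-linear $f$ when $\sum_iH_i\leq k-1$, and we do not optimize the smoothness required of $f$.

The sections are arranged as follows:
\begin{itemize}
\item Section 2 fixes notation and defines rough fields.
\item Section 3 proves the extension lemma and constructs the rough integral.
\item Section 4 solves equations driven by rough fields.
\item Section 5 treats fractional Brownian sheets and the wave equation.
\item Section 6 deals with global existence and its failure.
\end{itemize}

\section{Notation and framework}

Inequalities between vectors are read coordinate-wise, and $|\gamma|=\sum_i\gamma_i$ for $\gamma\in[0,\infty)^k$. We write $\langle p\rangle=1+|p|$ and $\mathbb N=\{0,1,\dots\}$. The norm of a vector-valued field is the largest norm of a component.

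\begin{defn}
Let $V_{i,\x}$ replace the $i$th argument of a function by $x_i$. For $A\subset\{1,\dots,k\}$ put $\square^A_{\x,\y}Y=\prod_{i\in A}(I-V_{i,\x})Y(\y)$. For $\alpha\in(0,1)^k$ and $Y$ defined on a box, set
\[
\|Y\|_\alpha=\sum_{A}\ \sup_{\x,\y}\frac{|\square^A_{\x,\y}Y|}{\prod_{i\in A}|y_i-x_i|^{\alpha_i}},
\]
and let $\cC^\alpha$ be the resulting Banach space. We write $[Y]_\alpha$ for the sum over $A\neq\emptyset$, and $|Y|_\alpha$ for the single term $A=\{1,\dots,k\}$. For this last $A$ we drop the superscript of $\square$.
\end{defn}

Unlike \cite{Har}, we include the increments of all intermediate orders. Three standard facts will be used. First, the discrete Leibniz rule gives $\|YZ\|_\alpha\leq\|Y\|_\alpha\|Z\|_\alpha$. Second,
\begin{equation}\label{eq:comp}
\begin{aligned}
\|F(Y)\|_\alpha&\leq C\|F\|_{C_b^{k}}(1+[Y]_\alpha)^k,\\
\|F(Y)-F(Z)\|_\alpha&\leq C\|F\|_{C_b^{k+1}}(1+[Y]_\alpha+[Z]_\alpha)^k\|Y-Z\|_\alpha .
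\end{aligned}
\end{equation}
For the first line, interpolate $Y$ multi-affinely between the corners of a rectangle, write the increment as the integral of a mixed derivative, and use the chain rule. The second line follows by applying the first to $F'$. Third, if $\alpha_i+\beta_i>1$ for all $i$, the Young integral satisfies
\begin{equation}\label{eq:Young}
\Big\|\int_{\zero}^{\cdot}g\,dX\Big\|_\alpha\leq C\|g\|_\beta|X|_\alpha .
\end{equation}
This follows by induction on $k$ from Young's estimate \cite{Young} for bounded bilinear maps between Banach spaces, since $\cC^\alpha=C^{\alpha_1}(\cC^{(\alpha_2,\dots,\alpha_k)})$.

From now on we fix exponents
\begin{equation}\label{eq:exp}
0<\alpha_i\leq\beta_i<1,\qquad \alpha_i+\beta_i>1 .
\end{equation}
Fields are defined on $\BB=[-2,2]^k$ unless we say otherwise. The driver $X\in\cC^\alpha$ takes values in $\R^d$, the fields $\xi\in\cC^\beta$ and $Y$ take values in $\R^{d'}$, and $f:\R^{d'}\to\R^{d'\times d}$. A field $\xi$ given on $[0,1]^k$ is extended by composing it with the projection onto that cube.

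We next split the integral into frequency blocks. Fix an even $\varphi\in C_c^\infty(-2,2)$ equal to $1$ on $[-1,1]$. Put $\chi(\z)=\prod_i\varphi(z_i)$ and $\kappa(t)=\frac12\operatorname{sgn}(t)\varphi(t/3)$. Then
\begin{equation}\label{eq:ind}
\kappa(x-z)-\kappa(-z)=1_{[0,x]}(z)\qquad\text{for }x\in[0,1]\text{ and a.e. }z\in[-2,2].
\end{equation}
Write $\kappa=\sum_{n\geq0}\kappa_n$, where $\hat\kappa_0=\varphi\hat\kappa$ and $\hat\kappa_n=(\varphi(2^{-n}\cdot)-\varphi(2^{1-n}\cdot))\hat\kappa$ for $n\geq1$. The $\kappa_n$ are odd Schwartz functions. Since $\kappa'$ is a Dirac mass plus a test function, for each $s\in\mathbb N$ we have
\begin{equation}\label{eq:kappa}
|\partial^s\hat\kappa_n(q)|\lesssim2^{-(s+1)n}1_{|q|\leq2^{n+1}},\qquad |\partial^s\kappa_n(t)|\lesssim2^{sn}\langle2^nt\rangle^{-2}.
\end{equation}
For $\m\in\mathbb N^k$, $n\in\mathbb N$, $j\leq d$ and $g\in\cC^\beta$, define
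\begin{gather*}
K_\m(\x,\z)=\prod_i\big(\kappa_{m_i}(x_i-z_i)-\kappa_{m_i}(-z_i)\big),\\
\cI^j_\m(g)(\x)=\int_\BB K_\m(\x,\z)\chi(\z)g(\z)X^j(d\z),\qquad \cI_n^j=\sum_{\max_im_i=n}\cI^j_\m .
\end{gather*}
These are Young integrals, and they are smooth in $\x$. For matrix-valued $g$ we write $\cI_n(g)^l=\sum_j\cI^j_n(g^{lj})$.

\begin{lem}\label{lem:blocks}
Let $X\in\cC^\gamma$ with $\gamma\geq\alpha$, and let $\lambda\in(0,1)^k$. Then $\|\cI^j_\m(g)\|_\lambda\lesssim2^{(\lambda-\gamma)\cdot\m}\|g\|_\beta|X|_\gamma$. Moreover $\sum_n\cI^j_n(g)=\int_\zero^\cdot g\,dX^j$ on $[0,1]^k$.
\end{lem}

\begin{proof}
By \eqref{eq:Young} the primitive $Z$ of $\chi g\,dX^j$ lies in $\cC^\gamma(\R^k)$. Integration by parts gives $\cI^j_\m(g)(\x)=\square_{\zero,\x}[(\kappa_{m_1}'\otimes\dots\otimes\kappa_{m_k}')*Z]$. Each $\kappa_m'$ has mean zero. Hence by \eqref{eq:kappa} the convolution is $O(2^{-\gamma\cdot\m}\|Z\|_\gamma)$, and a derivative $\partial_i$ costs a factor $2^{m_i}$. This gives the bound. The identity follows from \eqref{eq:ind} for smooth $X$, and by approximation in general.
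\end{proof}

Fix $c\in(0,1]$ and set
\[
L=\lceil2k/c\rceil,\qquad D=\lceil4k(k+1)/c\rceil,\qquad N_*=D^L,\qquad \|Z\|_{(n)}=\|Z\|_\alpha+2^{-kn}\|Z\|_\beta .
\]
A \emph{tree} $\tau$ is a finite rooted ordered tree in which each vertex $v$ has at most $D$ children and carries an index $j_v\leq d$. Its root is $o$, its number of vertices is $|\tau|$, and $\operatorname{ch}(v)$ is the set of children of $v$. Given \emph{levels} $n_v\in\mathbb N$ and scalar \emph{coefficients} $g_v\in\cC^\beta$, define recursively
\begin{equation}\label{eq:rec}
Z_v=\cI^{j_v}_{n_v}\Big(g_v\prod_{w\in\operatorname{ch}(v)}Z_w\Big),\qquad X_\tau(n,g)=Z_o .
\end{equation}

\begin{defn}[rough fields]
Let $\|X_\tau\|$ be the least constant $C$ such that, for all levels and coefficients,
\[
\|X_\tau(n,g)\|_{(n_o)}\leq C\prod_{v\in\tau}2^{-cn_v}\|g_v\|_\beta .
\]
Define $\|X_\tau-\tilde X_\tau\|$ in the same way, and put
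\[
\tn{X}=\max_{|\tau|\leq N_*}\|X_\tau\|^{1/|\tau|},\qquad \dist(X,\tilde X)=\max_{|\tau|\leq N_*}\|X_\tau-\tilde X_\tau\| .
\]
We call $X\in\cC^\alpha$ a \emph{rough field} if $\tn X<\infty$.
\end{defn}

The size $\tn X$ is homogeneous of degree one in $X$, and it is continuous with respect to $\dist$.

\begin{example}\label{ex:young}
Let $X\in\cC^\gamma$ with all $\gamma_i>\frac12$. Choose $\alpha=\beta$ and $c$ such that $\frac12<\alpha_i\leq\gamma_i-2c$. Lemma \ref{lem:blocks} gives $\|\cI^j_n(g)\|_\beta\lesssim2^{-cn}\|g\|_\beta|X|_\gamma$, and so $\tn X\lesssim|X|_\gamma$. Thus Young fields are rough fields.
\end{example}

\section{Extension lemma and rough integration for fields}

A subtree with root $w$ can always be absorbed into the coefficient of the parent of $w$. This costs $2^{kn_w}$, which is much more than the gain $2^{-cn_w}$. However, it only needs to be done at one generation in $L$, and we may choose which one.

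\begin{lem}[Extension lemma]\label{lem:ext}
For every tree $\tau$, of any size,
\[
\|X_\tau(n,g)\|_{(n_o)}\leq\tn X^{|\tau|}\prod_{v\in\tau}2^{-cn_v/2}\|g_v\|_\beta .
\]
If $\tn X,\tn{\tilde X}\leq1$, the same bound holds for $X_\tau-\tilde X_\tau$ with $|\tau|\,\dist(X,\tilde X)$ in place of $\tn X^{|\tau|}$.
\end{lem}

\begin{proof}
Divide the vertices other than $o$ into $L$ classes, according to their distance from $o$ modulo $L$. One of the classes, say $S$, satisfies $\sum_{w\in S}n_w\leq L^{-1}\sum_vn_v$. Separate each $w\in S$ from its parent. Every resulting piece has at most $L$ generations, and hence at most $N_*$ vertices.

Evaluate \eqref{eq:rec} piece by piece, regarding $Z_w$ for $w\in S$ as a factor of the coefficient at its parent. Since $\|\cdot\|_\beta$ is submultiplicative and $\|Z_w\|_\beta\leq2^{kn_w}\|Z_w\|_{(n_w)}$, induction over the pieces gives
\[
\|Z_o\|_{(n_o)}\leq\tn X^{|\tau|}\prod_{w\in S}2^{kn_w}\prod_{v\in\tau}2^{-cn_v}\|g_v\|_\beta .
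\]
The first claim follows because $k/L\leq c/2$. For the second, replace $X$ by $\tilde X$ in one piece at a time.
\end{proof}

We look for solutions of the form
\[
Y=\lim_{N\to\infty}Y^N,\qquad Y^N=\xi+\sum_{n\leq N}u_n,
\]
where the blocks $u_n\in\cC^\beta$ behave like trees. A \emph{marked tree} is a tree in which some leaves are marked. At a marked leaf $w$ we let $Z_w$ in \eqref{eq:rec} be a chosen component of $u_{n_w}$, and we denote the result by $X_\tau(n,g;u)$.

\begin{defn}
A sequence $u=(u_n)$ is \emph{$M$-controlled} by $X$ if, for all marked trees, levels and coefficients,
\[
\|X_\tau(n,g;u)\|_{(n_o)}\leq\prod_{v\in\tau}2^{-cn_v/2}\prod_{v\text{ unmarked}}M\|g_v\|_\beta .
\]
\end{defn}

The tree consisting of one marked vertex gives $\|u_n\|_{(n)}\leq2^{-cn/2}$. Hence $Y^N$ converges in $\cC^\alpha$, and $u$ belongs to the complete metric space
\[
\cU=\Big\{u:\ \|u\|_\cU:=\sup_n2^{-kn}\|u_n\|_\beta\leq1\Big\}.
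\]
The next lemma writes $f(Y^N)$ as a polynomial of degree $D$ in the blocks, with coefficients that are controlled by this weak norm alone. We abbreviate $\|f\|=\|f\|_{C_b^{D+k+1}}$.

\begin{lem}\label{lem:taylor}
Let $[\xi]_\beta\leq B$ and $u\in\cU$. There are fields $F_\n=F_\n(\xi,u)$ of $r$-linear maps, indexed by the words $\n\in\mathbb N^r$ with $0\leq r\leq D$, such that for all $N$
\begin{equation}\label{eq:taylor}
f(Y^N)=\sum_{r=0}^D\ \sum_{n_1,\dots,n_r\leq N}F_\n[u_{n_1},\dots,u_{n_r}].
\end{equation}
If $(\tilde\xi,\tilde u)$ is a second such pair, then
\begin{equation}\label{eq:F}
\begin{aligned}
\|F_\n\|_\beta&\leq C_B\|f\|2^{c|\n|/4},\\
\|F_\n-\tilde F_\n\|_\beta&\leq C_B\|f\|2^{c|\n|/4}\big(\|u-\tilde u\|_\cU+\|\xi-\tilde\xi\|_\beta\big).
\end{aligned}
\end{equation}
\end{lem}

\begin{proof}
Put $U(t)=\xi+\int_0^tu_{\lfloor s\rfloor}ds$, so that $U(N+1)=Y^N$. Apply the fundamental theorem of calculus $D$ times along $U$, and use the symmetry of the derivatives of $f$. This gives
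\[
f(U(t))=\sum_{r<D}\frac{f^{(r)}(\xi)}{r!}[U(t)-\xi]^{\otimes r}
+\frac1{D!}\int_{[0,t]^D}f^{(D)}\big(U(\min_st_s)\big)[U'(t_1),\dots,U'(t_D)]\,d\mathbf t .
\]
So \eqref{eq:taylor} holds with $F_\n=f^{(r)}(\xi)/r!$ for $r<D$, and with
\[
F_\n=\frac1{D!}\int_{\n+[0,1]^D}f^{(D)}\big(U(\min_st_s)\big)\,d\mathbf t\qquad\text{for }r=D .
\]
For $t\leq n+1$ we have $[U(t)]_\beta\leq C_B2^{kn}$ and $\|U(t)-\tilde U(t)\|_\beta\lesssim2^{kn}(\|u-\tilde u\|_\cU+\|\xi-\tilde\xi\|_\beta)$. By \eqref{eq:comp}, the bounds \eqref{eq:F} hold with the factor $2^{c|\n|/4}$ replaced by $1$ if $r<D$, and by $2^{k(k+1)\min_sn_s}$ if $r=D$. Finally, $k(k+1)\min_sn_s\leq k(k+1)|\n|/D\leq c|\n|/4$.
\end{proof}

\begin{thm}[Rough integration]\label{thm:int}
Let $u$ be $M$-controlled by $X$, and let $\|f\|<\infty$. Then $\cI_n(f(Y)):=\lim_N\cI_n(f(Y^N))$ exists in $\cC^\beta$ for each $n$, and
\[
\int_\zero^\cdot f(Y)\,dX:=\lim_{N\to\infty}\int_\zero^\cdot f(Y^N)\,dX=\sum_n\cI_n(f(Y))\qquad\text{in }\cC^\alpha([0,1]^k).
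\]
This is the classical integral if $X$ is smooth, and the Young integral in the setting of Example \ref{ex:young}.
\end{thm}

\begin{proof}
Each component of $\cI_n(F_\n[u_{n_1},\dots,u_{n_r}])$ is a finite sum of trees consisting of a root and $r$ marked leaves. By \eqref{eq:F} its norm $\|\cdot\|_{(n)}$ is at most $CM\|f\|2^{-cn/2}2^{-c|\n|/4}$. This is summable in $n$ and $\n$, so the convergence follows from \eqref{eq:taylor} and Lemma \ref{lem:blocks}. The last assertion holds because $Y^N\to Y$ in $\cC^\alpha$.
\end{proof}

\section{Differential equations driven by rough fields}

An \emph{$M$-controlled solution} of \eqref{eq:main} is an $M$-controlled sequence $u$ such that
\begin{equation}\label{eq:sol}
u_n=\cI_n(f(Y))\quad\text{for all }n,\qquad Y=\xi+\sum_nu_n .
\end{equation}
By Theorem \ref{thm:int}, the field $Y$ then satisfies \eqref{eq:main} on $[0,1]^k$. If $X$ is smooth, it is the unique classical solution.

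\begin{thm}\label{thm:det}
For each $B$ there are $\varepsilon_0,C>0$, depending only on $B,k,d,d',\alpha,\beta,c$, with the following property. If $M>0$ and
\[
\tn X\leq M,\qquad[\xi]_\beta\leq B,\qquad M\|f\|\leq\varepsilon_0,
\]
then \eqref{eq:main} has exactly one $M$-controlled solution, and $\|Y-\xi\|_\alpha\leq CM\|f\|$. If $(\tilde X,\tilde\xi)$ satisfies the same assumptions, then
\begin{equation}\label{eq:stab}
\|Y-\tilde Y\|_\alpha\leq C_{M}\big(\|\xi-\tilde\xi\|_\beta+\dist(X,\tilde X)\big),
\end{equation}
where $C_M$ depends in addition on $M$.
\end{thm}

\begin{proof}
Replacing $(X,f)$ by $(X/M,Mf)$, we may assume that $M=1$. We freeze the coefficients $F_\n$, solve the resulting polynomial equation by its tree series, and then find the coefficients by contraction.

\emph{(1) The fixed point.} Let $u\in\cU$. A \emph{labelled tree} is a tree with a level $n_v$ and a component index $l_v\leq d'$ at each vertex. If $v$ has children $w_1,\dots,w_r$, let $g_v$ be the entry $(l_v,j_v;l_{w_1},\dots,l_{w_r})$ of $F_{(n_{w_1},\dots,n_{w_r})}(\xi,u)$. Define $\Gamma(u)_n^l$ as the sum of the fields $X_\tau$, with these levels and coefficients, over all labelled trees with $(n_o,l_o)=(n,l)$. By Lemma \ref{lem:ext} and \eqref{eq:F}, the norm $\|\cdot\|_{(n)}$ of a term is at most
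\begin{equation}\label{eq:term}
(C_B\|f\|)^{|\tau|}\,2^{-cn/2}\prod_{v\neq o}2^{-cn_v/4}.
\end{equation}
There are at most $4^b$ ordered rooted trees with $b$ vertices, and summing over the labels costs a constant for each vertex. Thus for small $\varepsilon_0$,
\begin{equation}\label{eq:Gamma}
\|\Gamma(u)_n\|_{(n)}\leq2^{-cn/2}\sum_{b\geq1}(C_1\|f\|)^b\leq2C_1\|f\|2^{-cn/2}.
\end{equation}
To compare two sets of data, we change one coefficient at a time and then change $X$. This produces an extra factor $b$ in the sum, and so
\begin{equation}\label{eq:contr}
\|\Gamma(u)_n-\tilde\Gamma(\tilde u)_n\|_{(n)}\leq C_2\|f\|2^{-cn/2}\big(\|u-\tilde u\|_\cU+\|\xi-\tilde\xi\|_\beta+\dist(X,\tilde X)\big).
\end{equation}
For small $\varepsilon_0$ the map $\Gamma$ is therefore a contraction of $\cU$. Let $u$ be its fixed point. Summing \eqref{eq:Gamma} over $n$ bounds $\|Y-\xi\|_\alpha$. For two fixed points, \eqref{eq:contr} first bounds $\|u-\tilde u\|_\cU$, and then gives \eqref{eq:stab} on summing over $n$.

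\emph{(2) Existence.} In a marked tree, substitute the series $u_{n_w}=\Gamma(u)_{n_w}$ at each marked leaf $w$. This is legitimate, because the series converges absolutely in $\cC^\beta$ and \eqref{eq:rec} is a continuous multilinear map on $\cC^\beta$ for fixed levels. Apply Lemma \ref{lem:ext} to each grafted tree. As in \eqref{eq:Gamma}, the sum over the trees grafted at $w$ contributes a factor of at most $2C_1\|f\|2^{-cn_w/2}\leq2^{-cn_w/2}$. Hence $u$ is $1$-controlled.

The same substitution in \eqref{eq:taylor} shows that $\cI_n(f(Y^N))$ is the part of the series $\Gamma(u)_n$ in which all children of the root have level at most $N$. Letting $N\to\infty$ gives \eqref{eq:sol}.

\emph{(3) Uniqueness.} Let $u$ be any $1$-controlled solution. Then $u\in\cU$. Substituting \eqref{eq:sol} and \eqref{eq:taylor} into themselves, we write $u_n$ as a sum over the labelled trees of height at most $h$, in which exactly the vertices at depth $h$ are marked. A tree with $b\geq1$ unmarked vertices has at most $Db+1$ vertices. Since $u$ is controlled, the count following \eqref{eq:term} shows that the norms of all such terms add up to at most $(C_3\|f\|)^b$. For small $\varepsilon_0$ all these sums therefore converge absolutely. A tree with a marked vertex has $b\geq h$, so the total contribution of these trees tends to $0$ as $h\to\infty$. Hence $u=\Gamma(u)$.
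\end{proof}

\section{Equations driven by fractional Brownian sheets}

Let $H\in(0,1)^k$, and let $X^1,\dots,X^d$ be independent fractional Brownian sheets on $\R^k$ with index $H$. Thus $\dot X^j$ is a stationary Gaussian tempered distribution with spectral density proportional to $\prod_i|a_i|^{1-2H_i}$, and $X\in\cC^\alpha$ almost surely if $\alpha<H$. Given a smooth compactly supported probability density $\rho$ on $\R$ and $\epsilon\in(0,1]^k$, let $X^\epsilon$ be the convolution of $X$ with $\prod_i\epsilon_i^{-1}\rho(x_i/\epsilon_i)$. A \emph{mollifying sequence} is a choice of $\rho$ and of a deterministic sequence $\epsilon^{(l)}$ with $|\epsilon^{(l)}|\leq2^{-l}$.

Both the covariance and the kernels $K_\m$ are products over the $k$ directions. Wick's formula therefore reduces the estimate of a tree to integrals in one direction, which we now describe.

Consider a finite rooted forest with vertex set $V$, levels $n_v\in\mathbb N$ and numbers $p_v\in\R$. Let $\pi$ be a set of disjoint pairs of vertices. Let $\mathbb A$ be the space of $a\in\R^V$ such that $a_v=-a_w$ for $\{v,w\}\in\pi$, and $a_v=0$ for unpaired $v$. Define $q_v=a_v+p_v+\sum_{w\in\operatorname{ch}(v)}q_w$ recursively, and put
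\begin{equation}\label{eq:A}
\mathcal A=\int_{\mathbb A}\prod_{\{v,w\}\in\pi}\mu_{vw}(a_w)\prod_{v\in V}G_v(q_v)\,da .
\end{equation}
We assume that
\begin{enumerate}
\item[(i)] $|\mu_{vw}(a)|\lesssim|a|^{1-2H}$ and $|G_v(q)|\lesssim2^{-n_v}1_{|q|\leq2^{n_v+1}}$;
\item[(ii)] if $w$ is paired with its parent $v$, then $G_w=\hat\kappa_{n_w}$ and $\mu_{vw}$ is even.
\end{enumerate}
Here and in the next lemma, $H\in(\frac14,1)$ is a single number. Put $c_H=(4H-1)/3$ if $H\leq\frac12$, and $c_H=2H-1$ otherwise. In both cases $0<c_H\leq H$.

\begin{lem}\label{lem:diagram}
Let $0<\delta\leq c_H$ and $r=(\frac12-H)_++\delta/2$. Then, uniformly in the levels and in $p$,
\[
|\mathcal A|\lesssim\prod_{v\text{ a root}}2^{-Hn_v}\prod_{v\text{ not a root}}2^{-\delta n_v}\prod_{v\in V}\langle p_v\rangle^r .
\]
\end{lem}

\begin{proof}
We regard $n_v$ as the level of the edge from $v$ to its parent. A root carries a \emph{root edge}, which has only one endpoint. Let $n_v^*$ be the largest level of an edge at $v$. On the support of the integrand,
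\begin{equation}\label{eq:av}
|a_v|\lesssim2^{n_v^*}\langle p_v\rangle .
\end{equation}
In Steps 1--3 we assume that $H\leq\frac12$, and we write $s=\frac12-H$.

\emph{(1) Cancellation.} Suppose that $w$ is paired with its parent $v$, and let $\ell_w$ be the largest level of the other edges at $v$ or $w$. None of those edges joins a pair. Call $w$ \emph{exceptional} if $n_w>\ell_w$.

Among the $q$'s, the variable $a_w$ occurs only in $q_w=a_w+Q$, where
\[
Q=p_w+\sum_{w'\in\operatorname{ch}(w)}q_{w'}=q_v-p_v-\sum_{w'\in\operatorname{ch}(v)\setminus\{w\}}q_{w'} .
\]
So $|Q|\lesssim2^{\ell_w}\min(\langle p_v\rangle,\langle p_w\rangle)$ on the support of the other factors. Integration in $a_w$ yields $\Sigma(Q)=\int\mu_{vw}(a)\hat\kappa_{n_w}(a+Q)da$, and $\Sigma(0)=0$ by parity. By \eqref{eq:kappa}, we have $|\Sigma(Q)|\lesssim|Q|2^{(2s-1)n_w}$ for $|Q|\leq2^{n_w}$, and $|\Sigma(Q)|\lesssim|Q|^{2s}$ otherwise. As $2s+\delta\leq1$, in both cases
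\[
|\Sigma(Q)|\lesssim|Q|^{2s+\delta}2^{-\delta n_w}
\lesssim2^{-\delta(n_w-\ell_w)}\langle p_v\rangle^r\langle p_w\rangle^r\,2^{2s\ell_w}\int2^{-\ell_w}1_{|a+Q|\leq2^{\ell_w+1}}\,da .
\]
We use this bound for every exceptional $w$. For all other pairs we use $|\mu_{vw}|\lesssim|a_v|^s|a_w|^s$ and \eqref{eq:av}. Thus, having extracted the factors $2^{-\delta(n_w-\ell_w)}$ and $\prod_v\langle p_v\rangle^r$, we may lower each exceptional level $n_w$ to $\ell_w$. It remains to prove that, when no vertex is exceptional,
\begin{equation}\label{eq:vol}
\operatorname{vol}\{a\in\mathbb A:|q_v|\leq2^{n_v+1}\ \forall v\}\prod_v2^{sn_v^*-n_v}\lesssim\prod_{\text{roots}}2^{-Hn_v}\prod_{\text{others}}2^{-c_Hn_v}.
\end{equation}

\emph{(2) The volume.} The linear parts $\Lambda_v$ of the $q_v$ span the dual of $\mathbb A$. Select a basis from them greedily, in order of increasing level. The number of selected forms of level at least $\nu$ is
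\[
d_\nu=\dim\{a\in\mathbb A:\Lambda_v(a)=0\text{ whenever }n_v<\nu\}.
\]
Hence the volume is $O(2^{\sum_{\nu\geq1}d_\nu})$, uniformly in $p$. Let $E_\nu$ be the set of edges of level at least $\nu$, and $W_\nu$ the set of their endpoints. The left side of \eqref{eq:vol} is then bounded by a constant times
\begin{equation}\label{eq:scales}
\prod_{\nu\geq1}2^{d_\nu+s|W_\nu|-|E_\nu|}.
\end{equation}

\emph{(3) Counting at one scale.} Call the connected components of $(W_\nu,E_\nu)$ \emph{clusters}. A cluster with $b$ vertices is \emph{rooted} if it contains a root edge, and it then has $b$ edges. Otherwise it has $b-1\geq1$ edges. We call an unrooted cluster \emph{closed} if all its vertices are paired among themselves. For a closed cluster $b$ is even, and $b\neq2$ because no vertex is exceptional. We claim that
\begin{equation}\label{eq:dim}
d_\nu\leq\tfrac12|E_\nu|+\tfrac12\#\{\text{closed clusters}\}.
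\end{equation}

A vector $a$ in the space defining $d_\nu$ vanishes outside $W_\nu$, and has sum zero on each unrooted cluster. Form the multigraph whose nodes are the clusters and whose links are the pairs contained in $W_\nu$. Then $a$ is a flow on the links, conserved at each unrooted node. Consider a component of this multigraph with $t$ unrooted clusters and $b'$ vertices in total. It contains $b'-t$ edges of $E_\nu$ and at most $b'/2$ links. The conservation laws have rank $t$ if the component has a rooted cluster, and rank $t-1$ if not. Unless the component is a single unrooted cluster, the rank is at least $t/2$, and the flows have dimension at most $(b'-t)/2$. A single unrooted cluster has at most $(b'-1)/2$ links if it is not closed, and $b'/2$ links if it is. This proves \eqref{eq:dim}.

Consequently a cluster with $b$ vertices contributes to the exponent in \eqref{eq:scales} at most
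\[
\begin{cases}
-Hb&\text{if it is rooted},\\
\frac12-Hb\leq-c_H(b-1)&\text{if it is unrooted and not closed }(b\geq2),\\
1-Hb\leq-c_H(b-1)&\text{if it is closed }(b\geq4).
\end{cases}
\]
Since $c_H\leq H$, the two inequalities need only be checked at $b=2$ and $b=4$ respectively. So each root edge in $E_\nu$ gains $H$, and each other edge gains at least $c_H$. Summing over $\nu$ gives \eqref{eq:vol}.

\emph{(4) The case $H>\frac12$.} Take absolute values, and write each $|a|^{1-2H}$ as a superposition of indicators of symmetric intervals. If $a$ and $a'$ lie in $\{|a_v|\leq t_v,\ |q_v|\leq2^{n_v+1}\ \forall v\}$, then $(a-a')/2$ lies in the same set with $p=0$. Up to a constant we may therefore take $p=0$. Then \eqref{eq:av} gives
\[
|\mathcal A|\lesssim\prod_v2^{(1-H)n_v^*-n_v}=\prod_{\nu\geq1}2^{(1-H)|W_\nu|-|E_\nu|}.
\]
A rooted cluster contributes $-Hb$ to the exponent. An unrooted one contributes $1-Hb\leq-(2H-1)(b-1)$, because $b\geq2$.
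\end{proof}

The constant in Lemma \ref{lem:diagram} depends on the forest, but the exponents do not. This allows us to choose $c$ first and $N_*$ afterwards.

\begin{prop}\label{prop:lift}
Let $H\in(\frac14,1)^k$, assume \eqref{eq:exp}, and let $\alpha<H$. There are $c,\zeta>0$ such that, for all $\theta<\infty$,
\[
\E\tn X^\theta<\infty,\qquad\|\dist(X^\epsilon,X)\|_{L^\theta}\lesssim|\epsilon|^\zeta .
\]
\end{prop}

\begin{proof}
Our assumptions imply $\beta_i>\max(\frac12,1-H_i)$. Choose $\delta>0$ such that, for all $i$,
\[
\delta\leq c_{H_i},\qquad\alpha_i+\delta\leq H_i,\qquad\beta_i':=\max(\tfrac12,1-H_i)+2\delta<\beta_i .
\]
Put $r_i=(\frac12-H_i)_++\delta/2$ and $c=\delta/8$. It suffices to estimate one tree $\tau$, and to take $\theta\geq4/\delta$. By mollification and \eqref{eq:Young}, we may assume that the coefficients $g_v$ are smooth.

Replace each $\cI_{n_v}$ in \eqref{eq:rec} by one of its summands $\cI_{\m_v}$. By Fourier inversion, the result is a constant times $\int P(\x,\p)\prod_v\widehat{\chi g_v}(\p_v)\,d\p$, where
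\[
P(\x,\p)=\int\prod_{v\in\tau}K_{\m_v}(\z_{v^-},\z_v)\,e^{\ii\p_v\cdot\z_v}\,\dot X^{j_v}(\z_v)\,d\z_v .
\]
Here $v^-$ is the parent of $v$, and $\z_{o^-}=\x$. The kernel is a Schwartz function of $(\z_v)_v$, so $P$ is a polynomial of degree $|\tau|$ in the Gaussian field. Define $P^\epsilon$ in the same way from $X^\epsilon$, and let $P^0=P$.

\emph{(1) Second moments.} Let $\gamma\in\{0,1,2\}^k$. Expand $\E|2^{-\gamma\cdot\m_o}\partial_\x^\gamma P^\epsilon|^2$ by Wick's formula on two copies of $\tau$, and multiply out the differences in each $K_{\m_v}$. Choosing the term $\kappa_{m_{v,i}}(-z_{v,i})$ detaches $v$ from its parent in direction $i$ and makes it a root. Every resulting term is a product over $i$ of integrals of the form \eqref{eq:A}.

Condition (i) is clear. A vertex and its parent belong to the same copy of $\tau$, and their spectral weight $|a|^{1-2H_i}|\hat\rho(\epsilon_ia)|^2$ is even, so (ii) holds as well. Lemma \ref{lem:diagram} gives, uniformly in $\x$ and in $\epsilon$ (including $\epsilon=0$),
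\begin{equation}\label{eq:second}
2^{-\gamma\cdot\m_o}\|\partial^\gamma_\x P^\epsilon\|_{L^2}\lesssim R:=2^{-\alpha\cdot\m_o}\prod_{v,i}2^{-\delta m_{v,i}}\langle p_{v,i}\rangle^{r_i}.
\end{equation}
Let $\Theta=\prod_{v,i}2^{m_{v,i}}\langle p_{v,i}\rangle$. Take absolute values in the same expansion for $P^\epsilon-P$, and use \eqref{eq:av} and $|\hat\rho(\epsilon_ia)-1|\lesssim\epsilon_i|a|$. This bounds the left side of \eqref{eq:second} for $P^\epsilon-P$ by a constant times $|\epsilon|^{1/2}\Theta^{C_\tau}$. A geometric mean with \eqref{eq:second}, giving small weight to this crude bound, yields
\begin{equation}\label{eq:diff}
2^{-\gamma\cdot\m_o}\|\partial^\gamma_\x(P^\epsilon-P)\|_{L^2}\lesssim|\epsilon|^\zeta R\,\Theta^{\delta/2}
\end{equation}
for some $\zeta=\zeta(\tau)>0$.

\emph{(2) Uniformity in the coefficients.} View $P(\x)$ as an element of the Hilbert space $\mathcal H=L^2(\prod_{v,i}\langle p_{v,i}\rangle^{-2\beta_i'}d\p)$. The product Littlewood--Paley blocks of $\chi g$ have $L^2$ norms $O(2^{-\beta\cdot\m}\|g\|_\beta)$, and therefore $\int|\widehat{\chi g}(\p)|^2\prod_i\langle p_i\rangle^{2\beta_i'}d\p\lesssim\|g\|_\beta^2$. Applying the Cauchy--Schwarz inequality to all increments in $\x$, we obtain
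\begin{equation}\label{eq:HS}
\|X_\tau\|\lesssim\sum_{(\m_v)}\Big(\prod_v2^{c|\m_v|}\Big)\|P\|_{(n_o)},
\end{equation}
where $n_o=\max_im_{o,i}$ and the last norm is that of an $\mathcal H$-valued field.

Since $2r_i+\delta-2\beta_i'=-1-2\delta$, the squares of \eqref{eq:second} and \eqref{eq:diff} are integrable against the weight of $\mathcal H$. By the equivalence of moments of Hilbert-valued Gaussian polynomials,
\[
2^{-\gamma\cdot\m_o}\|\partial^\gamma P(\x)\|_{L^\theta(\Omega;\mathcal H)}\lesssim2^{-\alpha\cdot\m_o}\prod_v2^{-\delta|\m_v|/2}.
\]
The same bound holds for $P^\epsilon-P$ with an extra factor $|\epsilon|^\zeta$.

\emph{(3) Uniformity in $\x$.} The fundamental theorem of calculus on boxes with sides $2^{-m_{o,i}}$ gives
\[
\sup_\BB|F|^\theta\lesssim2^{|\m_o|}\sum_{\gamma\in\{0,1\}^k}\int_\BB|2^{-\gamma\cdot\m_o}\partial^\gamma F|^\theta .
\]
We also have $\|F\|_\lambda\lesssim2^{\lambda\cdot\m_o}\max_{\gamma\in\{0,1\}^k}\sup_\BB|2^{-\gamma\cdot\m_o}\partial^\gamma F|$. Use this with $\lambda=\alpha$ and $\lambda=\beta$, and note that $(\beta-\alpha)\cdot\m_o\leq kn_o$ and $1/\theta\leq\delta/4$. It follows that the $L^\theta(\Omega)$ norm of $\|P\|_{(n_o)}$ is $O(\prod_v2^{-\delta|\m_v|/4})$. As $c=\delta/8$, the sum \eqref{eq:HS} converges in $L^\theta$. The same argument applies to $X^\epsilon_\tau-X_\tau$.
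\end{proof}

We can now prove the main result. For $T\in\{1,\frac12,\frac14,\dots\}$ write $X^T(\x)=X(Tx_1,x_2,\dots,x_k)$, and define $\xi^T$ likewise. Equation \eqref{eq:main} on $S_T=[0,T]\times[0,1]^{k-1}$ is equation \eqref{eq:main} on $[0,1]^k$ for the data $(X^T,\xi^T)$, and we understand controlled solutions on $S_T$ in this sense.

\begin{thm}\label{thm:fbs}
Let $k\geq1$ and $H\in(\frac14,1)^k$, assume \eqref{eq:exp}, and let $\alpha<H$.
\begin{enumerate}
\item Almost surely, for every $f\in C^\infty$ and every $\xi\in\cC^\beta$ there are $M,T>0$ such that \eqref{eq:main} has exactly one $M$-controlled solution $Y$ on $S_T$.
\item For every mollifying sequence, almost surely and for all such $(f,\xi)$, the classical solutions $Y^\epsilon$ driven by $X^\epsilon$ eventually exist on $S_T$ and converge to $Y$ in $\cC^\alpha(S_T)$.
\end{enumerate}
In particular, the limit depends neither on $\rho$ nor on the ratios of the $\epsilon_i$, and the field $Y$ does not depend on $\varphi$.
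\end{thm}

\begin{proof}
Every controlled sequence satisfies $\|Y^N-\xi\|_\infty\leq\sum_n2^{-cn/2}$. We may therefore cut off $f$ outside a large ball, and choose $M$ with $M\|f\|\leq\varepsilon_0$. By self-similarity, $\tn{X^T}$ has the law of $T^{H_1}\tn X$. Hence $\E\sum_T\tn{X^T}<\infty$, and almost surely $\tn{X^T}\to0$. Choose $T$ with $\tn{X^T}<M$. Since $[\xi^T]_\beta\leq[\xi]_\beta$, Theorem \ref{thm:det} proves (1).

The field $(X^\epsilon)^T$ is the mollification of $X^T$ with parameters $(\epsilon_1/T,\epsilon_2,\dots,\epsilon_k)$. By Proposition \ref{prop:lift} and the Borel--Cantelli lemma, almost surely $\dist((X^\epsilon)^T,X^T)\to0$ for every dyadic $T$. Eventually $\tn{(X^\epsilon)^T}\leq M$, and (2) follows from \eqref{eq:stab}. The null sets involve only $X$.
\end{proof}

The obstruction found in \cite{CQ} for $k=1$ persists for every $k$, even if only one direction is too rough.

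\begin{prop}\label{prop:sharp}
Suppose that $\min_iH_i\leq\frac14$. Consider the system $dY^1=dX^1$, $dY^2=Y^1dX^2$ with $\xi=0$. For every $\x>\zero$ we have $|Y^{\epsilon,2}(\x)|\to\infty$ in probability as $\epsilon\to0$.
\end{prop}

\begin{proof}
Let $e_t(a)=\int_0^te^{\ii az}dz$. The variance of $Y^{\epsilon,2}(\x)$ is a positive constant times
\[
\prod_i\iint\frac{|e_{x_i}(a+b)-e_{x_i}(b)|^2}{a^2}\,|\hat\rho(\epsilon_ia)\hat\rho(\epsilon_ib)|^2\,|ab|^{1-2H_i}\,da\,db .
\]
By Fatou's lemma, each factor has a positive lower limit. For large $a$ and $|a+b|\leq1$, the limiting integrand is at least a positive constant times $a^{-4H_i}$. Hence a factor with $H_i\leq\frac14$ tends to infinity. A Gaussian polynomial $Z$ of degree two satisfies $\mathbb P(|Z|\leq\lambda)\leq C(\lambda/\|Z\|_{L^2})^{1/2}$ by the Carbery--Wright inequality \cite{CaW}, and the claim follows.
\end{proof}

Now let $k=2$ and $H=(\frac12,\frac12)$, so that $\dot X$ is space-time white noise. In null coordinates, the Cauchy problem for the wave equation reads
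\begin{equation}\label{eq:wave}
Y(\x)=\xi(\x)+\int_{\z\leq\x}f(Y(\z))\,\sigma(\z)X(d\z),\qquad\sigma=1_{\{z_1+z_2>0\}},
\end{equation}
where $\xi(\x)=\xi_1(x_1)+\xi_2(x_2)$ is the free wave determined by the initial data.

\begin{cor}\label{cor:wave}
Assume \eqref{eq:exp} with $\alpha_1,\alpha_2<\frac12$. Almost surely, for every smooth $f$, every $\xi$ locally in $\cC^\beta$ and every bounded segment of the line $z_1+z_2=0$, equation \eqref{eq:wave} has a solution in a neighbourhood of the segment. On each square of a finite cover of the segment, it is the unique controlled solution given by Theorem \ref{thm:det}. It is the limit in $\cC^\alpha$ of the classical solutions driven by $\sigma_l\dot X^{\epsilon^{(l)}}$, for suitable deterministic sequences of smooth cut-offs $\sigma_l\to\sigma$ and parameters $\epsilon^{(l)}\to0$.
\end{cor}

\begin{proof}
For any deterministic measurable $\sigma$ with $|\sigma|\leq1$, let $X_\sigma$ be the primitive of $\sigma\dot X$. We first check \eqref{eq:second} for $X_\sigma$, without mollification. In the variables $\z_v$, a Wick pair identifies its two points and inserts a factor $\sigma^2$. A term in which an edge joins a pair vanishes, because $\kappa_m(0)=0$. In the other terms we take absolute values, which removes $\sigma$ and $\p$. By \eqref{eq:kappa}, $2^{-sm}|\partial^s\kappa_m(t)|\lesssim\Phi(2^mt)$, where $\Phi=(1+t^2)^{-1}*(t^{-2}\sin^2t)$ has a bounded Fourier transform supported in $[-2,2]$. We are left with products of integrals \eqref{eq:A} for which (i) holds and (ii) is vacuous. This proves \eqref{eq:second}.

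The proof of Proposition \ref{prop:lift} now shows that $\tn{X_\sigma}$ has all moments. By dominated convergence, it also shows that $\dist(X_{\sigma_l},X_\sigma)\to0$ in $L^\theta$ if $|\sigma_l|\leq1$ and $\sigma_l\to\sigma$ almost everywhere.

On a square $[s-T,s]\times[-s,T-s]$ with $T$ dyadic and $s\in\frac T2\mathbb Z$, equation \eqref{eq:wave} is of the form \eqref{eq:main}. After rescaling to $[0,1]^2$, its driver has the law of $TX_{\sigma'}$ with $\sigma'=1_{\{z_1+z_2>1\}}$. A neighbourhood of a bounded segment is covered by $O(1/T)$ of these squares. By the Borel--Cantelli lemma, the largest of the sizes $\tn{\cdot}$ of their drivers tends to $0$ almost surely, so Theorem \ref{thm:det} applies for small $T$.

Finally, take smooth $\sigma_l$ with $0\leq\sigma_l\leq\sigma$ and $\sigma_l\to\sigma$. A smooth $\sigma_l$ can be absorbed into the coefficients $g_v$, so $\sigma_l\dot X^\epsilon\to\sigma_l\dot X$ with respect to $\dist$ as $\epsilon\to0$. A diagonal sequence converges almost surely on each of the countably many squares. Then \eqref{eq:stab} gives the approximation, and hence also the agreement of the solutions on overlaps.
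\end{proof}

\begin{rem}
A drift $f_0(Y)\,d\z$ can be added in Theorem \ref{thm:fbs} and Corollary \ref{cor:wave} by including the component $X^0(\x)=x_1\cdots x_k$. Its vertices are unpaired in Lemma \ref{lem:diagram}, and under rescaling it shrinks faster than the noise.
\end{rem}

\section{Global solutions}

Let $h$ be dyadic, and divide $[0,1]^k$ into the cells $Q=\z_Q+[0,h]^k$. Write $X^Q(\x)=X(\z_Q+h\x)$, and likewise for other fields. We write $Q'\leq Q$ if $\z_{Q'}\leq\z_Q$. In that case $\pi_{QQ'}\x$ is obtained from $\x$ by setting $x_i=1$ in each direction where $z_{Q',i}<z_{Q,i}$. We write $Q'\to Q$ if in addition $z_{Q',i}=z_{Q,i}$ for some $i$. For each $Q$ there are at most $kh^{1-k}$ such cells $Q'$, including $Q$ itself. For smooth or Young drivers, \eqref{eq:main} is equivalent to
\begin{equation}\label{eq:cells}
Y^Q(\x)=\xi^Q(\x)+y_Q+\sum_{Q'\to Q}\int_\zero^{\pi_{QQ'}\x}f(Y^{Q'})\,dX^{Q'},\qquad\x\in[0,1]^k,
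\end{equation}
with the constants $y_Q=\int_\zero^{\z_Q}f(Y)dX$. A cell thus feels $O(h^{1-k})$ drivers of size $h^{|\alpha|}$. This count gives the correct threshold.

\begin{thm}\label{thm:young}
Let $\alpha\in(\frac12,1)^k$, and consider fields on $[0,1]^k$.
\begin{enumerate}
\item If $|\alpha|\geq k-1$, then for all $X,\xi\in\cC^\alpha$ and $f\in C_b^{k+1}$ the Young equation \eqref{eq:main} has a unique solution in $\cC^\alpha$.
\item If $|\alpha|<k-1$, there are scalar $X\in\cC^\alpha$, $\xi\in C^\infty$ and $f\in C_b^\infty$ for which \eqref{eq:main} has no continuous solution on $[0,1]^k$.
\end{enumerate}
\end{thm}

\begin{proof}
(1) Suppose first that $|X|_\alpha\leq\eta$, where $\eta$ is small in terms of $f$, $\alpha$ and the dimensions only. Then $|X^Q|_\alpha\leq\eta h^{k-1}$. Choose $h$ such that $[\xi^Q]_\alpha\leq\frac12$ for all $Q$. We construct $Z^Q=\int_\zero^\cdot f(Y^Q)dX^Q$ with $\|Z^Q\|_\alpha\leq h^{k-1}/(2k)$, taking the cells in increasing order. For any candidate $Z^Q$ in this ball, the right side of \eqref{eq:cells} has seminorm $[\cdot]_\alpha$ at most $1$. By \eqref{eq:comp} and \eqref{eq:Young}, the map defining $Z^Q$ is bounded by $C\eta h^{k-1}$ and has Lipschitz constant at most $C\eta$. It is therefore a contraction of the ball. This solves the equation for arbitrary $\xi$.

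For general $X$, first take cells with $|X^Q|_\alpha\leq\eta$. Solve \eqref{eq:cells} cell by cell with the result just proved, including the contribution of the earlier cells in the boundary term. For uniqueness, given two solutions, take $h$ so small that \eqref{eq:comp} and \eqref{eq:Young} give a Lipschitz constant below $1$ on each cell, and compare them cell by cell.

(2) Here $k\geq3$. We let oscillations of $Y$ in $k-1$ directions resonate with $X$ and create faster oscillations in the remaining direction.

Take $f\in C_b^\infty$ with $f=0$ on $(-\infty,k-\frac32]$ and $f=1$ on $[k-1,\infty)$. Take $\psi,\omega\in C_c^\infty((0,1);[0,1])$ with the following property: $\omega$ increases from $0$ to $1$ within an interval where $\psi=1$, decreases to $0$ within a later interval where $\psi=0$, and is locally constant elsewhere. Fix an integer $b$ with $b(k-1-|\alpha|)>|\alpha|$.

For $j\geq0$, divide $I_j=[1-2^{-j},1-2^{-j-1}]$ into $2\cdot2^{bj}$ equal periods, of length $h_j=2^{-(b+1)j-2}$. Let $I_j^-$ and $I_j^+$ be the left and right halves of $I_j$. Let $\psi_j$ consist of a copy of $\psi$ on each period of $I_j$, and let $\omega_j^\pm$ consist of a copy of $2^{-bj}\omega$ on each period of $I_j^\pm$. These functions vanish elsewhere. Then $G_j^\pm(t)=\int_0^t((\omega_j^\pm)')_+$ rises from $0$ to $1$ across $I_j^\pm$.

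For each $i$ choose a non-constant sign vector $(s_l)_{l\neq i}$, which is possible because $k\geq3$. Let $\mathcal S_i$ consist of this vector and its negative. Put $\xi(\x)=\sum_l\psi_0(x_l)$ and
\begin{align*}
X(\x)&=\frac12\sum_{j\geq0}\sum_i\sum_{s\in\mathcal S_i}\psi_{j+1}(x_i)\prod_{l\neq i}\omega_j^{s_l}(x_l),\\
Y(\x)&=\xi(\x)+\frac12\sum_{j\geq0}\sum_i\sum_{s\in\mathcal S_i}\psi_{j+1}(x_i)\prod_{l\neq i}G_j^{s_l}(x_l).
\end{align*}
The terms of $X$ with index $j$ have norm $O(2^{-bj(k-1)}h_{j+1}^{-|\alpha|})$ in $\cC^\alpha$. This is summable by the choice of $b$, so $X\in\cC^\alpha$. On $[0,1)^k$ both sums are locally finite, and hence smooth.

We claim that $Y$ solves \eqref{eq:main} on $[0,1)^k$. The mixed derivative $\partial_1\cdots\partial_k$ of the term $(j,i,s)$, in either sum, is supported in the box $\{x_i\in I_{j+1},\ x_l\in I_j^{s_l}\text{ for }l\neq i\}$. These boxes have disjoint interiors. On this box, the terms of $Y$ with index $j-1$ (or $\xi$, if $j=0$) add up to $\sum_{l\neq i}\psi_j(x_l)$. The term $(j,i,s)$ lies in $[0,\frac12]$. The term $(j,i,-s)$ vanishes, because $s_l=-$ for some $l$, and then $G_j^+(x_l)=0$. All other terms vanish because their factor $\psi$ does.

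Consider a point of the box where all $(\omega_j^{s_l})'(x_l)$ are non-zero. If they are all positive, then $Y\geq k-1$ and $f(Y)=1$. Otherwise $Y\leq k-\frac32$ and $f(Y)=0$. Therefore, on the whole box,
\[
f(Y)\dot X=\tfrac12\psi_{j+1}'(x_i)\prod_{l\neq i}\big((\omega_j^{s_l})'(x_l)\big)_+=\partial_1\cdots\partial_k(Y-\xi).
\]
Since $Y=\xi$ whenever a coordinate is zero, the claim follows.

By classical uniqueness, any continuous solution equals $Y$ on $[0,1)^k$. But on $I_j^k$ we have $Y=\sum_l\psi_j(x_l)$, which takes both values $0$ and $k$. So $Y$ has no limit at $(1,\dots,1)$.
\end{proof}

For fractional sheets, the same count applies below the Young regime.

\begin{thm}\label{thm:global}
In the setting of Theorem \ref{thm:fbs}, the convergence of $Y^\epsilon$ holds in $\cC^\alpha([0,1]^k)$, with a limit that does not depend on the mollifying sequence, in each of the following cases:
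\begin{enumerate}
\item $|H|>k-1$ and $f\in C_b^\infty$;
\item $f$ is affine.
\end{enumerate}
The null set does not depend on $(f,\xi)$.
\end{thm}

\begin{proof}
Split each integral in \eqref{eq:cells} into the blocks $\cI_n(\cdot)\circ\pi_{QQ'}$, with $\cI_n$ built from $X^{Q'}$. Each vertex $v$ of a tree now also carries a cell $Q_v\leq Q_{v^-}$, where $Q_{o^-}$ is the cell in which the tree is evaluated. Lemma \ref{lem:ext} holds for these trees with the same proof. Let $M_h$ be the corresponding size $\tn{\cdot}$, maximized over all choices of cells.

The fields $h^{-|H|}\dot X^Q$ are jointly distributed as translates of $\dot X$. In \eqref{eq:A}, the translations multiply $\mu_{vw}$ by a phase, which does not affect (i). If $Q_v$ and $Q_{v^-}$ differ in direction $i$, then the edge of $v$ is evaluated at a fixed point, so $v$ is a root in that direction. If they agree in direction $i$, the pair $\{v,v^-\}$ has no phase. Hence (ii) holds too. The proof of Proposition \ref{prop:lift} therefore bounds all moments of $h^{-|H||\tau|}\|X_\tau\|$, uniformly in $h$ and in the cells. There are $O(h^{-k(N_*+1)})$ choices of cells. By the Borel--Cantelli lemma, almost surely
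\[
M_h=o(h^{|H|-\eta})\qquad\text{for every }\eta>0 .
\]
For each fixed $h$, the trees of $X^\epsilon$ converge almost surely to those of $X$, as before.

(1) Regard $y=(y_Q)$ in \eqref{eq:cells} as a free parameter. The proof of Theorem \ref{thm:det} applies to this system, with norms maximized over $Q$. The only change is that the sum over labels costs an extra factor $kh^{1-k}$ for each vertex. The smallness condition becomes $kh^{1-k}M_h\|f\|<\varepsilon_0$, which holds for small $h$. It does not involve $y$, because $[\xi^Q+y_Q]_\beta=[\xi^Q]_\beta$. We obtain solutions $Y^Q(y)$ that are Lipschitz in $y$, and $Y^{\epsilon,Q}(y)\to Y^Q(y)$ in $\cC^\alpha$, uniformly in $y$.

Let $Q^-$ be the cell with upper corner $\z_Q$. Put $\Psi_Q(y)=(Y^{Q^-}(y)-\xi^{Q^-})(1,\dots,1)$, or $\Psi_Q=0$ if there is no such cell, and define $\Psi^\epsilon$ likewise. For smooth noise the system is classical and triangular, so $\Psi^\epsilon_Q(y)$ depends only on the $y_{Q'}$ with $Q'\leq Q^-$. The constants belonging to the true solution $Y^\epsilon$ form a fixed point of $\Psi^\epsilon$, and are thus obtained by iterating $\Psi^\epsilon$ exactly $1/h$ times from $0$. They converge to the same iterate of $\Psi$. Hence $Y^\epsilon$ converges on each cell, and so on the cube.

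(2) Omit $y_Q$ from \eqref{eq:cells}, and sum over all $Q'\leq Q$ instead. For affine $f$, the tree series of Theorem \ref{thm:det} contains only chains, and its coefficients are entries of $f'$ and, at the leaf, of $f(\xi^Q)$. A chain with $b$ vertices admits at most $(b+1)^{k/h}$ monotone choices of cells. By Lemma \ref{lem:ext}, the series is dominated by a multiple of
\[
\sum_{b\geq1}(b+1)^{k/h}(C|f'|M_h)^{b-1},
\]
which converges for small $h$. The sum of the series is then continuous with respect to $\dist$, and for smooth noise it is the classical solution. This gives the convergence.
\end{proof}

\end{document}
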